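\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\vol}{vol}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{q}[prop]{Question}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Convex projective Dehn filling in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge4$ we build a compact $d$-manifold, infinitely many of whose Dehn fillings carry properly convex projective structures with Zariski dense holonomy. These closed manifolds have bounded Hilbert volume and infinitely many homotopy types. Hence Wang's finiteness theorem, which holds for strictly convex manifolds, fails for irreducible properly convex manifolds in every dimension $d\ge4$. All the structures come from bulging a single piecewise hyperbolic space whose codimension 3 strata have tori as links.
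\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article shows that a form of Thurston's Dehn filling theorem holds in all dimensions once hyperbolic structures are replaced by convex projective ones.

An open set $\Omega\subset\mathbb{RP}^d$ is \emph{properly convex} if it is bounded and convex in an affine chart. A \emph{properly convex manifold} is a quotient $\Omega/\Gamma$ by a discrete torsion-free group of projective transformations, called its \emph{holonomy}. It is \emph{strictly convex} if $\partial\Omega$ contains no segment, and \emph{irreducible} if no finite index subgroup of $\Gamma$ preserves a proper projective subspace. The Hilbert metric of $\Omega$ gives it a volume. For a hyperbolic manifold, $\Omega$ is an ellipsoid and this is the usual volume.

In dimension 3, filling the cusps of one hyperbolic manifold yields infinitely many closed hyperbolic manifolds of bounded volume \cite{Th}. In dimension $d\ge4$ this is impossible: by Wang \cite{Wa}, only finitely many closed hyperbolic $d$-manifolds have volume below a given bound. Cooper, Long, and Tillmann \cite{CLT} extended this finiteness to homeomorphism types of closed strictly convex manifolds. It fails trivially for reducible manifolds, such as the product of a hyperbolic manifold with a short circle. What remains is the following.

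\begin{q}\label{q:main}
Let $d\ge4$. Are there only finitely many closed irreducible properly convex $d$-manifolds of bounded volume, up to homeomorphism? Or can one manifold have infinitely many such Dehn fillings?
\end{q}

We answer this question in every dimension.

\begin{thm}\label{thm:A}
For every $d\ge4$ there are infinitely many pairwise non-homotopy equivalent closed properly convex $d$-manifolds with Zariski dense holonomy and uniformly bounded volume.
\end{thm}

Here is the precise statement. Let $T$ be a 2-torus with a basis of $H_1(T)$, and let $N$ be a compact manifold with boundary components $C_1\times T,\dots,C_n\times T$. For coprime $p,q$, the \emph{Dehn filling} $N(p,q)$ is obtained by attaching $C_i\times W$ to each component, where $W$ is the solid torus bounded by $T$ with meridian $(p,q)$.

\begin{thm}\label{thm:B}
For every $d\ge4$ there exist $\epsilon>0$ and a compact connected oriented $d$-manifold $N$, whose boundary is a non-empty union of products $C_i\times T$ with $C_i$ closed hyperbolic $(d-3)$-manifolds, such that the following holds for the coprime pairs $(p,q)$ with $p>1/\epsilon$ and $|q/p-1|<\epsilon$.
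\begin{enumerate}
\item $N(p,q)$ has a properly convex structure with Zariski dense holonomy.
\item The volumes of these structures are bounded.
\item Each homotopy type occurs for only finitely many $(p,q)$.
\end{enumerate}
\end{thm}

Some comments:
\begin{itemize}
\item For $d=4$ the $C_i$ are circles. So $\partial N$ consists of 3-tori, and the $N(p,q)$ are Dehn fillings in the classical sense.
\item Zariski density implies that the domains are irreducible and not symmetric.
\item Choi, Lee, and Marquis \cite{CLM} asked for a cusped \emph{hyperbolic} manifold of dimension $d\ge4$ \emph{almost all} of whose fillings are properly convex. We do not answer that stronger question. Our $N$ does not come from a cusped hyperbolic manifold, and we use a sector of slopes, with the same slope on all boundary components.
\end{itemize}

\subsection{Known results}
Three earlier constructions are close to ours.

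{\slshape Reflection groups}. For $d=4,5,6$, Choi, Lee, and Marquis \cite{CLM} found cusped hyperbolic orbifolds with infinitely many properly convex generalized Dehn fillings. These fillings are orbifolds with torsion of unbounded order, so their manifold covers have unbounded degree.

{\slshape A manifold filling}. Lee, Marquis, and Riolo \cite{LMR} obtained a closed properly convex 4-manifold by filling a cusped hyperbolic one. To our knowledge, no infinite family of irreducible manifold fillings was known in any dimension $d\ge4$.

{\slshape Bulging arithmetic pieces}. Kapovich \cite{Ka} removed the codimension 2 singularity of some Gromov--Thurston cone-manifolds \cite{GT} by bulging along the adjacent hypersurfaces. Blayac and Viaggi \cite{BV} instead bulged until the holonomy around the singularity became expanding. They then blew the singularity up to a totally geodesic boundary and doubled. This gave irreducible non-symmetric, non-strictly convex examples in every dimension.

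Our proof applies the idea of Blayac and Viaggi to singularities of codimension 3. The new points are an explicit family of bulgings of a spherical torus, and a way of realizing it inside a compact space.

\subsection*{Outline}
\begin{itemize}
\item Section \ref{sec:ideas}: \emph{Ingredients of the proof}.
\item Section \ref{sec:convex}: \emph{Convex projective geometry}. A criterion for convexity.
\item Section \ref{sec:tori}: \emph{Bulged tori}. The local model and the filling equations.
\item Section \ref{sec:blocks}: \emph{Hyperbolic building blocks}. The pieces and their gluing pattern.
\item Section \ref{sec:fill}: \emph{Blowup and filling}. Property (1) of Theorem \ref{thm:B}.
\item Section \ref{sec:voltop}: \emph{Volume and topology}. Properties (2) and (3).
\end{itemize}

\section{Ingredients of the proof}\label{sec:ideas}

\subsubsection*{A spherical torus}
Cut each square of the grid $\Z^2$ along both diagonals, and replace each of the resulting triangles by the spherical triangle with angles $\pi/2,\pi/3,\pi/3$. Dividing by translations gives a piecewise spherical torus $T$, with cone angle $8\pi/3$ at the lattice points. Bulging along the four families of lines removes these singularities projectively, provided that the four parameters satisfy one quadratic equation. We get a three-parameter family of representations $\pi_1(T)\to{\rm GL}_3(\R)$.

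\subsubsection*{Filling}
At a special parameter $z^*$ the holonomy has a Jordan block of size 3, which plays the role of a cusp. Nearby, the block can split into one real and two complex eigenvalues. Requiring that a slope become a full turn imposes three equations, and we solve them with our three parameters. If $T$ is the link of a codimension 3 stratum $C$, we can then replace $C$ by a totally geodesic $C\times\mathbb S^1$.

\subsubsection*{Blowup}
We make $T$ appear as a link by gluing arithmetic hyperbolic manifolds with corners. A facet of such a piece can correspond to a diagonal at one stratum and to a grid line at another. We therefore use a second type of link, in which the parameters are rotated by $\pi/4$. Its holonomy at $z^*$ is diagonalizable, and we blow up the corresponding strata and double, as in \cite{BV}.

\subsubsection*{Convexity}
The Lorentzian forms of the pieces fit together into a $\mc C^1$ function. Convexity of the closed manifold follows from convexity properties of this function.

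\section{Convex projective geometry}\label{sec:convex}

Our projective manifolds $M$ have charts in the sphere of rays of $\R^{d+1}$, with transition maps given by a cocycle in ${\rm GL}_{d+1}(\R)$. The \emph{cone} of a connected $M$ is
\[
\mc C=\{(p,v): p\in\tilde M,\ v\text{ in the ray }\dev(p)\}.
\]
It is an affine manifold with developing map $D(p,v)=v$. The group $\pi_1(M)\times\R_+$ acts on it properly and affinely, with quotient $M$.

\begin{defi}[Potential]
A \emph{potential} is a continuous function $\phi:\mc C\to\R$ such that $\phi(tv)=\phi(v)-\log t$ for $t>0$, and $\phi\circ g-\phi$ is constant for each $g\in\pi_1(M)$. It is \emph{strongly convex} at a point if, in an affine chart near that point, it is the sum of a convex function and a positive definite quadratic form.
\end{defi}

The following is a non-smooth version of a criterion going back to Koszul \cite{Ko}.

\begin{prop}\label{prop:koszul}
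A closed connected projective manifold with an everywhere strongly convex potential $\phi$ is properly convex.
\end{prop}

\begin{proof}
Fix a Riemannian metric on $\mc C$ invariant under $\pi_1(M)\times\R_+$. By compactness there is $c>0$ such that every affine geodesic $s$ exists for time $c/|s'(0)|$ and satisfies $(\phi\circ s)''\ge c|s'|^2$ as distributions. If $s$ cannot be extended to a finite time $t_0$, then $|s'(t)|\ge c/(t_0-t)$. Integrating twice, $\phi(s(t))\to+\infty$ as $t\to t_0$.

Fix $x\in\mc C$. The set of endpoints of geodesics $[0,1]\to\mc C$ starting at $x$ is open. Suppose that such endpoints $y_n$ converge to $y$. The initial velocities converge to $v=D(y)-D(x)$. By convexity, $\phi$ is uniformly bounded above on these geodesics. So it is bounded above on the geodesic with velocity $v$, for the times in $[0,1]$ at which the latter exists. This geodesic therefore exists on $[0,1]$, and it ends at $y$.

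Thus any two points are joined by a geodesic, so $D$ is injective with convex image. The function $e^{-\phi}$ is positive and homogeneous of degree 1 with convex superlevel sets, hence concave. It would be constant on any complete line in $D(\mc C)$, so there is no such line.
\end{proof}

\begin{cor}\label{cor:koszul}
Let $M$ be a closed connected projective manifold with a locally convex potential $\phi_0$ which is strongly convex outside a compact set $K\subset M$. Suppose that $K$ has an open neighborhood, each component of which embeds in a properly convex manifold, compatibly with the cones. Then $M$ is properly convex.
\end{cor}

\begin{proof}
On the cone over a properly convex domain, $\frac1{d+1}$ times the logarithm of the characteristic function is smooth with positive definite Hessian. A linear automorphism $g$ changes it by $-\frac1{d+1}\log|\det g|$ (see \cite{Vi63}). Potentials with this transformation rule are the sections of a bundle of affine lines over $M$. So a partition of unity gives a smooth potential $\phi_1$ which is strongly convex near $K$. For small $\delta>0$, the potential $(1-\delta)\phi_0+\delta\phi_1$ is strongly convex everywhere.
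\end{proof}

By \emph{volume} we mean the Busemann volume of the Hilbert metric. In an affine chart, its density is inversely proportional to the Lebesgue measure of the unit ball of the Hilbert norm. It decreases when the domain grows.

\section{Bulged tori}\label{sec:tori}

\subsection{Bulging around a corner}
Let $\sigma$ be an orthogonal reflection and $t\in(-1,1)$. The map
\[
R_\sigma(t)=\frac{\sigma+t}{1+t}
\]
fixes the mirror of $\sigma$ and multiplies its normal by $-\frac{1-t}{1+t}$. It is self-adjoint, with inverse $R_\sigma(-t)$. To \emph{glue with parameter $t$} a copy of a polyhedral cone $\Delta$ along a facet, with reflection $\sigma$, means to place it at $R_\sigma(t)\Delta$. Seen from the copy, the parameter is $-t$. A vector $v$ and its copy $v'$ satisfy
\begin{equation}\label{eq:glue}
(1-t)v+(1+t)v'=v+\sigma v.
\end{equation}

\begin{defi}[Admissible Parameters]
A family $z=(z_j)_{j\in\Z/8}$ in $(-1,1)$ is \emph{admissible} if
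\[
z_{j+4}=-z_j\qquad\text{and}\qquad z_0z_1+z_1z_2+z_2z_3+z_3z_4=1.
\]
These conditions are invariant under shifting the index. We only consider admissible $z$ close to the family $z^*$ given by
\[
(z^*_0,z^*_1,z^*_2,z^*_3)=\left(\tfrac{\sqrt3}2,\tfrac1{\sqrt3},\tfrac{\sqrt3}2,0\right).
\]
\end{defi}

\begin{lemma}\label{lem:corner}
Glue cyclically eight wedges of angle $\pi/3$ with parameters $z_j,z_{j+1},\dots,z_{j+7}$, or four wedges of angle $\pi/2$ with parameters $z_j,z_{j+2},z_{j+4},z_{j+6}$. Then the holonomy around the edge is trivial, and the wedges wind around it exactly once.
\end{lemma}

\begin{proof}
We work in the plane normal to the edge. The right-angled case is clear, since the gluing maps are diagonal.

For the angle $\pi/3$, let $\sigma,\sigma'$ be the two reflections and put
\[
B=R_\sigma(z_0)R_{\sigma'}(z_1)R_\sigma(z_2)R_{\sigma'}(z_3).
\]
As $z_{j+4}=-z_j$, the holonomy is $B(B^*)^{-1}$. Expand $(\sigma+z_0)(\sigma'+z_1)(\sigma+z_2)(\sigma'+z_3)$ and use $(\sigma\sigma')^2=\sigma'\sigma$. Up to self-adjoint terms we get
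\[
(z_0z_1+z_1z_2+z_2z_3)\,\sigma\sigma'+(1+z_0z_3)\,\sigma'\sigma .
\]
The two coefficients are equal by admissibility, so $B=B^*$.

The winding number is locally constant in $z$, so we compute it at $z^*$. By \eqref{eq:glue}, the developed unit vectors $p_j$ on the walls satisfy
\[
(1-z_j)p_{j-1}+(1+z_j)p_{j+1}=p_j.
\]
Put $b=\sqrt3/2$. The linear form with values $0,1$ on $p_{-1},p_0$ takes the values
\[
0,\ 1,\ \tfrac1{1+b},\ \tfrac{1-b}{1+b},\ 0,\ -\tfrac{1-b}{1+b},\ -\tfrac1{1+b},\ -1,\ 0
\]
on $p_{-1},\dots,p_7$. So four wedges fill one half-plane, and the other four fill the opposite one.
\end{proof}

The identity $B=B^*$ has the form of Cherednik's reflection equation \cite{Ch}.

\subsection{The two links}
Let $U$ be a Euclidean 3-space with a root system of type $A_3$, with roots of square norm 2. Denote the simple reflections by $\sigma_1,\sigma_2,\sigma_3$. The Weyl chamber is spanned by the fundamental weights $\omega_i$, and
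\[
\omega_1+\sigma_1\omega_1=\omega_3+\sigma_3\omega_3=\omega_2,\qquad \omega_2+\sigma_2\omega_2=\omega_1+\omega_3.
\]

Let $\E$ be the plane triangulated by the grid $\Z^2$ and the diagonals of its squares. Give color 2 to the centers of the squares. Give color 1 or 3 to the lattice point $(i,j)$ according to the parity of $i+j$. Identify each triangle with the spherical triangle of the Weyl chamber, with the vertex of color $i$ at $\omega_i$.

Let $\mc K$ be the Euclidean cone over $\E$ without its apex, and let $\|y\|$ denote the distance to the apex. Fix a large even integer $m$, to be specified in Lemma \ref{lem:cat}, and set
\[
L=m\Z^2,\qquad T=\E/L.
\]

\begin{defi}[Index and Type]
Let $k\in\{0,1\}$. If a side of a triangle of $\E$ has outward normal $e^{ij\pi/4}$ in the plane, its \emph{index of type $k$} is $j+k\in\Z/8$. The \emph{link of type $k$} is obtained by gluing the chambers of $\mc K$ with parameter $z_{j+k}$ across such a side.
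\end{defi}

By Lemma \ref{lem:corner}, each link has a developing map $\dev:\mc K\to U$. It is a local homeomorphism, linear on the chambers, and equivariant for a linear action of $L$.

We write the formulas for type 0; for type 1, shift the indices of $z$ by one. Let $u_{i,j}$ and $v_{i,j}$ be the developed weights at $(i,j)$ and at $(i+\frac12,j+\frac12)$. By \eqref{eq:glue},
\begin{equation}\label{eq:system}
\begin{aligned}
(1-z_1)u_{i,j}+(1+z_1)u_{i+1,j+1}&=v_{i,j},\\
(1-z_{-1})u_{i,j+1}+(1+z_{-1})u_{i+1,j}&=v_{i,j},\\
(1-z_0)v_{i-1,j}+(1+z_0)v_{i,j}&=u_{i,j}+u_{i,j+1},\\
(1-z_2)v_{i,j-1}+(1+z_2)v_{i,j}&=u_{i,j}+u_{i+1,j}.
\end{aligned}
\end{equation}
A solution of \eqref{eq:system} in any vector space is determined by its values on one triangle. So it is the image of the developed solution under a unique linear map.

Put $\alpha=(z_1+z_{-1})/2$ and $\beta=(z_1-z_{-1})/2$. Admissibility becomes $2z_0\alpha+2z_2\beta=1$.

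\begin{lemma}\label{lem:exp}
Let $\xi,\eta$ lie in a commutative real algebra, with $1\pm\xi$ and $1\pm\eta$ invertible. Put $e=1+\alpha\xi+\beta\eta$, and suppose that
\begin{equation}\label{eq:conics}
\xi\eta+\beta\xi+\alpha\eta=0,\quad 2e(1+z_0\xi)=1-\xi^2,\quad 2e(1+z_2\eta)=1-\eta^2.
\end{equation}
Then, with $G=\frac{1+\xi}{1-\xi}$ and $H=\frac{1+\eta}{1-\eta}$, a solution of \eqref{eq:system} is
\[
u_{i,j}=G^iH^j,\qquad v_{i,j}=\frac{2e\,G^iH^j}{(1-\xi)(1-\eta)}.
\]
\end{lemma}

\begin{proof}
After clearing denominators, the first two equations of \eqref{eq:system} read $e\pm(\xi\eta+\beta\xi+\alpha\eta)=e$. The last two become the last two of \eqref{eq:conics}.
\end{proof}

We will use the next observation twice.

\begin{lemma}\label{lem:complete}
A local homeomorphism $\mc K\to\R^3$ which is equivariant for an action of $L\times\R_+$ by translations is a homeomorphism.
\end{lemma}

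\begin{proof}
The action on $\mc K$ is cocompact, so the pulled back Euclidean metric is complete and the map is a covering.
\end{proof}

\subsection{The link of type 1}

\begin{prop}\label{prop:type1}
For $z$ near $z^*$ there are linear coordinates $(y_+,y_-,y_0)$ on $U$ in which the link of type 1 develops homeomorphically onto the positive octant. The group $L$ acts diagonally by positive characters $\chi_+,\chi_-,\chi_0$. The forms $\log\chi_\pm$ are independent, and
\[
\chi_0=\chi_+^{c_+}\chi_-^{c_-}\quad\text{with}\quad c_\pm>0,\quad c_++c_-<1.
\]
\end{prop}

\begin{proof}
At $z^*$, after the shift, we have $\alpha=\sqrt3/2$, $\beta=0$, $z_0=1/\sqrt3$, and $z_2=0$. Then \eqref{eq:conics} has the three real solutions
\[
(\xi,\eta,e)=\left(-\tfrac{\sqrt3}2,\pm\tfrac1{\sqrt2},\tfrac14\right),\qquad\left(-\tfrac1{\sqrt3},0,\tfrac12\right),
\]
for which
\[
(G,H)=\left((2-\sqrt3)^2,(3+2\sqrt2)^{\pm1}\right),\qquad(2-\sqrt3,1).
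\]
They give linear forms $y_\pm,y_0$ on $U$ which are positive on $\dev(\mc K)$. These forms are eigenvectors of $L$, with $\chi_0=(\chi_+\chi_-)^{1/4}$.

The element $(0,m)$ has distinct eigenvalues, so the common eigenvectors and the characters vary continuously with $z$. The eigenvectors stay positive over a fundamental domain of $L$, hence everywhere. Now apply Lemma \ref{lem:complete} to their logarithms.
\end{proof}

\subsection{The link of type 0}
We write $A\asymp B$ if $A/B$ is bounded between positive constants independent of the slope.

\begin{prop}\label{prop:type0}
Fix a neighborhood of $z^*$. Let $\gamma=(mp,-mq)\in L$, with $p$ large and $q/p$ close to $1$. Then there are an admissible $z$ in this neighborhood and linear coordinates $(y_0,\zeta)\in\R\times\C$ on $U$ such that, for the link of type 0:
\begin{enumerate}
\item The holonomy of $\gamma$ is trivial, and $\dev$ induces a homeomorphism from $\mc K/\langle\gamma\rangle$ onto $\{y_0>0,\ \zeta\ne0\}$.
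\item $L$ acts diagonally by a positive character $\chi_0$ and a complex character $\chi$, with $|\chi|=\chi_0^a$ and $1-a\asymp p^{-2}$. The linear form $\log\chi_0$ has norm $\asymp1$.
\item The function $\mu=(|\zeta|/y_0^a)^{1/(1-a)}$ satisfies $\mu(\dev(y))\asymp\|y\|$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf A cubic algebra}. Put $\lambda=2z_0\alpha$, so that $2z_2\beta=1-\lambda$. Then $(\alpha,\beta,\lambda)$ are local coordinates on the admissible parameters. At $z^*$ we have $\alpha=\beta=1/\sqrt{12}$ and $\lambda=1/2$. For a variable $w$, set
\[
s=\tfrac12+w,\qquad s'=\tfrac12-w,\qquad\xi=-\alpha/s,\qquad\eta=-\beta/s'.
\]
The first equation of \eqref{eq:conics} holds identically. The second, multiplied by $s^2s'$, is $f_z(w)=0$, where
\[
f_z=ss'(\lambda-s)-\alpha^2s'(s'-s+\lambda)+\beta^2s(2s-\lambda).
\]
Exchanging $(\alpha,s,\lambda)$ with $(\beta,s',1-\lambda)$ changes the sign of $f_z$, so the third equation is also $f_z=0$. In the local coordinates $t=\lambda-\frac12$, $S=\alpha^2+\beta^2$, $D=\alpha^2-\beta^2$, we have
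\begin{equation}\label{eq:cubic}
f_z=w^3-(t+2D)w^2+\left(\tfrac32S-\tfrac14+tD\right)w+\left(\tfrac t4-\tfrac D4-\tfrac{tS}2\right).
\end{equation}
In particular $f_{z^*}=w^3$.

Lemma \ref{lem:exp} now gives a linear map from $U$ to $A=\R[w]/(f_z)$. Its image contains all powers of $G=\frac{s-\alpha}{s+\alpha}$, which generates $A$. So it is an isomorphism, and we identify $U$ with $A$.

At $z=z^*$ and $w=0$ we have $\xi=\eta=-1/\sqrt3$ and $e=2/3$. Hence the functions $1,G,H,GH,v_{0,0}$ of $w$ have real parts bounded below by a positive constant on a fixed disk around $0$, for all $z$ near $z^*$. So $\dev$ takes values in the units of $A$. It lifts through $\exp:A\to A^\times$ to a map for which $(i,j)$ acts by the translation $i\log G+j\log H$, with principal logarithms. This lift is a homeomorphism by Lemma \ref{lem:complete}.

{\bf Property (1)}. Put $\kappa=q/p$, $\varepsilon=2\pi/(mp)$, and
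\[
\psi(w)=\log G-\kappa\log H.
\]
We want $mp\,\psi$ to take the values $0,\pm2\pi i$ at the roots of $f_z$. At $z=z^*$ and $\kappa=1$,
\[
\psi(w)=\ell(\tfrac12+w)-\ell(\tfrac12-w),\qquad\text{where }\ell(s)=\log\frac{s-\alpha}{s+\alpha},
\]
so $\psi$ is invertible near $0$. Our requirement is the equality of real monic cubics
\begin{equation}\label{eq:filling}
f_z(w)=\big(w-\psi^{-1}(0)\big)\big(w-\psi^{-1}(i\varepsilon)\big)\big(w-\psi^{-1}(-i\varepsilon)\big).
\end{equation}
Both sides are analytic in $(z,\kappa,\varepsilon)$, and they agree at $(z^*,1,0)$.

For $\kappa=1$ and $\varepsilon=0$ the right side is $(w-w_0)^3$, where $w_0$ solves $\xi=\eta$. Thus $w_0=D/(2(\alpha+\beta)^2)$, and $dw_0=\frac32dD$ at $z^*$. By \eqref{eq:cubic}, the three coefficients of the difference of the two sides have differentials
\[
-dt+\tfrac52\,dD,\qquad\tfrac32\,dS,\qquad\tfrac16\,dt-\tfrac14\,dD.
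\]
These are independent. So the implicit function theorem solves \eqref{eq:filling} for $z$, for all $(\kappa,\varepsilon)$ near $(1,0)$.

Let $y_0$ and $\zeta$ be the evaluations at the roots $\psi^{-1}(0)$ and $\psi^{-1}(i\varepsilon)$. They identify $A$ with $\R\times\C$, and $\gamma$ acts on logarithms by the translation $(0,2\pi i)$. This proves (1).

{\bf Property (2)}. The forms $\log\chi_0$ and $\log|\chi|$ on $\R^2$ vanish on $\gamma$, so we compare them on $(1,1)$. Their values there are $h(0)$ and ${\rm Re}\,h(i\varepsilon)$, where $h=(\log G+\log H)\circ\psi^{-1}$. At $z=z^*$ and $\kappa=1$, we have
\[
h(0)=2\ell(\tfrac12)<0,\qquad h''(0)=2\ell''(\tfrac12)/\psi'(0)^2<0.
\]
Hence, uniformly for nearby parameters,
\[
1-a=\frac{h''(0)}{2h(0)}\,\varepsilon^2+O(\varepsilon^4)\asymp p^{-2}.
\]

{\bf Property (3)}. Both functions are homogeneous of degree 1 and invariant under $\Z^2$. So we may assume that $\|y\|=1$ and that $y$ lies over the unit square. Then $\dev(y)$ is a non-negative combination of $1,G,H,GH,v_{0,0}$. As a function of $\psi$, its logarithm is holomorphic and uniformly bounded on a fixed disk, and real on the real axis. Therefore $\log y_0=O(1)$ and $\log|\zeta|-\log y_0=O(\varepsilon^2)$. It follows that
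\[
\log\mu=\log y_0+\frac{\log|\zeta|-\log y_0}{1-a}=O(1).\qedhere
\]
\end{proof}

\section{Hyperbolic building blocks}\label{sec:blocks}

From now on $d\ge4$. Faces of codimension $1$, $2$, $3$ are called \emph{facets}, \emph{corners}, \emph{peaks}.

\subsection{An arithmetic chamber}
We use a congruence argument of the kind found in \cite{GT,CD}. Let $\mc O=\Z[\sqrt2]$. Equip $\mc O^{d+1}$ with the orthogonal sum $Q$ of the root lattice $A_3$ and the form $x_4^2+\dots+x_d^2-\sqrt2\,x_{d+1}^2$. It has signature $(d,1)$, and its Galois conjugate is positive definite.

For a large integer $n$, the principal congruence subgroup $\Gamma(n)$ of the group of integral isometries of $\H^d$ is cocompact, torsion-free, and orientation preserving.

\begin{fact}[Bergeron--Haglund--Wise \cite{BHW}]\label{fact:bhw}
Every convex-cocompact subgroup of $\Gamma(n)$ is an intersection of finite index subgroups.
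\end{fact}

Let $\mc N$ be the set of vectors $v\in\mc O^{d+1}$ with $Q(v)=2$ which are congruent modulo $n$ to a root of $A_3$. It is invariant under $\Gamma(n)$ and under the reflections in its elements. The hyperplanes $v^\perp$ form a locally finite family.

Let $P$ be a closed chamber of this family which meets $A_3^\perp$, and let $\Lambda$ be its stabilizer in $\Gamma(n)$. Then $P$ is a Coxeter polyhedron, and
\[
X=P/\Lambda
\]
is a compact oriented hyperbolic manifold with corners.

\begin{lemma}\label{lem:congruence}
Given $R>0$, the following holds for large $n$. Any family of facets of $P$ which are pairwise at distance at most $R$ has a common point. Their inward normals have the Gram matrix of a set of simple roots of $A_3$, and are distinct modulo $n$.
\end{lemma}

\begin{proof}
Let $v,v'\in\mc N$ be congruent to the roots $r,r'$, with hyperplanes at distance at most $R$. The number $\langle v,v'\rangle-\langle r,r'\rangle$ lies in $n\mc O$. It is bounded by $2\cosh R+2$, and its conjugate by $4$. So it vanishes for large $n$.

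Thus the normals of the family have the Gram matrix of the corresponding roots. As $Q$ has no isotropic vector over $\mc O$, they span a positive definite space, isometric to the span of these roots. Their reflections generate a finite group, so the facets meet (see \cite{Vi85}). The normals are then simple roots of a subsystem of $A_3$, whose type is $A_1$, $A_1\times A_1$, $A_2$, or $A_3$.
\end{proof}

So $X$ is locally modeled on the Weyl chamber of $A_3$ times $\R^{d-3}$, its faces are embedded, and it has at least one peak. Each peak is a closed oriented manifold $\H^{d-3}/\Theta$, where $\Theta$ fixes the three normals.

\subsection{Separability of boundaries}

\begin{lemma}\label{lem:boundary}
Suppose that $R$ is large, and let $\Pi$ be $P$ or a facet of $P$. Then every component of $\partial\Pi$ is simply connected and quasi-convex in $\H^d$.
\end{lemma}

\begin{proof}
Call the codimension 1 faces of $\Pi$ its \emph{sides}. The dihedral angles of $\Pi$ are angles or side lengths of our spherical triangle, so they lie in $[\pi/4,\pi/2]$. By Lemma \ref{lem:congruence}, disjoint sides are at distance more than $R$, and pairwise adjacent sides have a common point.

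Let $F_1,\dots,F_k$ be a path, or a cycle with $k\ge4$, without chords in the adjacency graph of the sides. Choose $p_i\in F_i\cap F_{i+1}$ minimizing the length of the polygon through the $p_i$. For a path, we also prescribe endpoints in $F_1$ and $F_k$, and discard an extreme edge if it has length zero. For a cycle, the minimum exists because sides at positive distance have no common ideal point.

The edge $[p_{i-1},p_i]$ joins $F_{i-1}$ to $F_{i+1}$, so it is longer than $R$. As $\Pi$ has no obtuse angle, its orthogonal projection to the span of $F_i\cap F_{i+1}$ lies in $F_i\cap F_{i+1}$. Hence $p_i$ also minimizes the length among all points of that span. By the first variation formula, the two edges leave $p_i$ with opposite components along the span. So their angle is at least the dihedral angle, and thus at least $\pi/4$.

For large $R$, a polygon with such edges and angles is a uniform quasi-geodesic and cannot be closed. The case of paths gives quasi-convexity. The case of cycles shows that every cycle of length at least 4 has a chord. Since every triangle is filled in the nerve of the sides, the components of the nerve are simply connected. The sides are convex, so the same holds for $\partial\Pi$.
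\end{proof}

We fix such $R$ and $n$.

\begin{cor}\label{cor:cover}
Let $X'$ be a finite cover of $X$. Suppose that we are given finite coverings of the components of $\partial X'$, or of the boundary components of the facets of $X'$. Then they all become trivial after pulling back to a further finite cover of $X'$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:boundary}, the fundamental group of such a component is a convex-cocompact subgroup $J$ of $\pi_1(X')$. The kernel $J_0$ of the monodromy has finite index in $J$. By Fact \ref{fact:bhw}, some finite index subgroup of $\pi_1(X')$ meets $J$ in $J_0$. Intersect the normal cores of these finitely many subgroups.
\end{proof}

\subsection{The gluing pattern}
Let $\mc S$ be the finite set of pairs $(\Delta,k)$, where $\Delta$ is a triangle of $T$ and $k\in\{0,1\}$. For each color $i$, consider the side of $\Delta$ opposite to the vertex of color $i$. Let $r_i:\mc S\to\mc S$ be the involution that crosses this side, and let $j_i:\mc S\to\Z/8$ be its index of type $k$.

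The next lemma is the reason for using both types.

\begin{lemma}\label{lem:symmetry}
The isomorphism class of $(\mc S;r_i,j_i)$ does not depend on $i$. That of $(\mc S;r_i,j_i;r_{i'},j_{i'})$ depends only on $|i-i'|$.
\end{lemma}

\begin{proof}
An orbit of $r_i$ is a pair with indices $j,j+4$, and is determined by $j$ modulo 4. If $|i-i'|=1$, an orbit of $\langle r_i,r_{i'}\rangle$ is a cycle of length 8 along which the index increases by 1 at each step. It is determined by $j_i$ modulo 2. If $|i-i'|=2$, it is a cycle of length 4 along which the index increases by 2. It is determined by $j_i$ modulo 4.

For $k=0$, the index $j_2$ is equidistributed among the even classes, and $j_1,j_3$ among the odd ones. For $k=1$ the parities are exchanged. So in each case all the possible orbits occur equally often.
\end{proof}

\begin{defi}[Marking]
Let $Z$ be a union of faces of a finite cover $X'$ of $X$. A \emph{marking} of $Z$ consists of:
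\begin{itemize}
\item A covering $\hat Z\to Z$ of degree $|\mc S|$, possibly disconnected.
\item For each facet $F$ of $X'$, a deck involution $r_F$ and a locally constant function $j_F$ with values in $\Z/8$, on the part of $\hat Z$ over $Z\cap F$.
\end{itemize}
For each $x\in Z$, number the facets through $x$ so that their normals correspond to simple roots. We require that the fiber over $x$, with the $r_F,j_F$ of these facets, be isomorphic to $\mc S$ with the corresponding $r_i,j_i$.
\end{defi}

\begin{prop}\label{prop:marking}
Some finite cover of $X$ has a marking.
\end{prop}

\begin{proof}
Mark each peak $C$ by $C\times\mc S$. We extend the marking successively to the faces of codimension $2$, $1$, and $0$.

Let $\Phi$ be a face whose boundary is marked, and suppose that the covering is trivial over each component of $\partial\Phi$. Take $\Phi\times\mc S$, with the involutions and indices corresponding to the facets that contain $\Phi$. There are at most two such facets. So Lemma \ref{lem:symmetry} gives, over each component of $\partial\Phi$, an isomorphism with the existing covering that respects these data. Gluing by these isomorphisms extends the marking to $\Phi$.

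The triviality assumption holds for corners by construction. For facets, and then for the whole manifold, it holds after pulling back the marking to a finite cover given by Corollary \ref{cor:cover}.
\end{proof}

\section{Blowup and filling}\label{sec:fill}

\subsection{The gluing}
Let $\hat X$ be the total space of a marking given by Proposition \ref{prop:marking}. Let $Y$ be the quotient of $\hat X\times\{\pm1\}$ by the identifications $(x,\pm1)\sim(r_Fx,\mp1)$. Let $Y^\circ$ be the complement in $Y$ of the images of the peaks.

The signs make $Y^\circ$ an oriented manifold. They do not change the links, because the triangles of $T$ can be colored black and white with neighbors of opposite colors. Thus:
\begin{itemize}
\item Each corner of $Y$ is surrounded by eight or four wedges, with indices as in Lemma \ref{lem:corner}.
\item Each peak $C=\H^{d-3}/\Theta$ of $Y$ has a neighborhood $C\times{\rm cone}(T)$, with the indices of type 0 or of type 1.
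\end{itemize}

Let $z$ be admissible and close to $z^*$. Glue the hyperbolic pieces with parameter $z_j$ across each facet of index $j$. By Lemma \ref{lem:corner}, this defines a projective structure on $Y^\circ$, whose charts depend continuously on $z$.

Near a peak, write $\R^{d+1}=\R^{d-3,1}\oplus U$. The gluing maps fix the first factor, and $\Theta$ fixes the second. Put $|x|=\sqrt{-Q(x)}$ on the future cone of $\R^{d-3,1}$; this is a concave function. For a small fixed $\rho_0$, the punctured neighborhood of the peak is the \emph{tube}
\[
\left\{(x,y):\ y\in\mc K,\ \rho:=\|y\|/|x|<\rho_0\right\}/\,(\Theta\times L\times\R_+),
\]
with developing map $(x,\dev(y))$.

Remove the neighborhoods $\{\rho<\rho_0/2\}$ of all peaks from $Y$. Double the result along its boundary components of type 1. Let $N$ be a connected component with non-empty boundary. Its boundary components are products $C\times T$ of type 0. We use the basis $(m,0),(0,-m)$ of $H_1(T)=L$.

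For the rest of the paper, $(p,q)$ is a coprime pair, and $\gamma$ and $z$ are as in Proposition \ref{prop:type0}.

\subsection{Blowing up the peaks of type 1}
This step follows \cite{BV}. Use Proposition \ref{prop:type1}, and put $c=1-c_+-c_-$. On the set of $(x,y)$ with $x$ in the future cone, $y_\pm>0$, and $y_0\in\R$, consider
\[
\tau=\frac{y_0}{y_+^{c_+}y_-^{c_-}|x|^c}.
\]
The functions $x/|x|$, $\log(y_\pm/|x|)$, and $\tau$ identify the quotient of this set by $\Theta\times L\times\R_+$ with $C\times T\times\R$. The tube lies in $\{\tau>0\}$. There $\tau/\rho^c$ is a continuous positive function on the compact link $T$, so the tube is a one-sided neighborhood of $\{\tau=0\}$.

We add the hypersurface $\{\tau=0\}$, and attach the second copy of $Y^\circ$ on its other side by the reflection $y_0\mapsto-y_0$. The resulting neighborhood of the hypersurface lies in the quotient of $\{|\tau|<\tau_0\}$, for some $\tau_0$. This set is properly convex, since a weighted geometric mean of positive concave functions is concave.

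\subsection{Filling the peaks of type 0}
Use Proposition \ref{prop:type0}. On the set of $(x,y_0,\zeta)$ with $x$ in the future cone, $y_0>0$, and $\zeta\in\C$, consider
\[
\tau=\mu(y_0,\zeta)/|x|.
\]
The quotient of this set by $\Theta\times(L/\langle\gamma\rangle)\times\R_+$ is the product of $C$ with an open solid torus of meridian $\gamma$. The tube embeds in the complement of the core $\{\zeta=0\}$, and on it we have
\begin{equation}\label{eq:taurho}
\tau\asymp\rho.
\end{equation}
So the tube is a punctured neighborhood of the core, and we add the core. The filled tube lies in the quotient of a set
\[
\{\tau<\tau_0\}=\left\{|\zeta|<y_0^a\,(\tau_0|x|)^{1-a}\right\},
\]
which is properly convex because $0<a<1$.

In both constructions, the positive level sets of $\tau$ are cross-sections of the radial lines of the cone. So the component containing $N$ of the closed projective manifold just obtained is homeomorphic to $N(p,q)$.

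\subsection{Convexity}

\begin{proof}[Proof of Theorem \ref{thm:B}, Property (1)]
The forms $Q$ of the pieces define an invariant function on the cone of $Y^\circ$, still denoted by $Q$. Across a facet it changes from $Q$ to $Q\circ R_\sigma(t)^{-1}$. The difference is a multiple of the square of the linear form defining the facet. Hence $Q$ is $\mc C^1$.

On the negative cone of a Lorentzian form, $-\frac12\log(-Q)$ has positive definite Hessian. Being $\mc C^1$ and piecewise of this form, $-\frac12\log(-Q)$ is a strongly convex potential on $Y^\circ$. On each tube it equals $-\log|x|-\frac12\log(1-\rho^2)$. Replace it there by
\[
\phi_0=\max\left\{-\tfrac12\log(-Q),\ -\log|x|-\tfrac12\log(1-\rho_0^2/4)\right\}.
\]
This is locally convex, and nothing has changed where $\rho\ge\rho_0/2$. Where $\rho\le\rho_0/2$, it equals $-\log|x|$ plus a constant. So it extends to a locally convex potential across the added cores and hypersurfaces. By Corollary \ref{cor:koszul}, $N(p,q)$ is properly convex.

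The holonomy contains a finite index subgroup of $\Lambda$. As $d\ge4$, the polyhedron $P$ has no vertex in $\H^d$, so it is the convex hull of the limit set of this subgroup. The limit set therefore lies in no proper subsphere, and the Zariski closure of the holonomy contains ${\rm SO}_0(d,1)$ (see \cite{CG}).

The Lie algebra $\mathfrak{so}(d,1)$ is maximal in $\mathfrak{sl}_{d+1}(\R)$. A generator of $L/\langle\gamma\rangle$ has the eigenvalue $1$ with multiplicity $d-2\ge2$, and three eigenvalues of modulus greater than $1$. So no non-trivial power of it is a multiple of an element of ${\rm O}(d,1)$. Hence the holonomy is Zariski dense.
\end{proof}

\section{Volume and topology}\label{sec:voltop}

\subsection{The volumes are bounded}

\begin{proof}[Proof of Theorem \ref{thm:B}, Property (2)]
All the constants below are independent of $(p,q)$. By \eqref{eq:taurho}, there is $\tau_1>0$ such that each filled tube contains the quotient of $\{\tau<\tau_1\}$. There is also $\rho_1>0$ such that $\{\tau\le\tau_1/4\}$ contains $\{\rho\le\rho_1\}$.

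Consider the part of $N(p,q)$ outside the sets $\{\rho<\rho_1\}$ of type 0. Its projective structure varies continuously with $z$, which stays in a compact set. So it is covered by a bounded number of balls in charts, each contained in a chart ball of twice the radius. By monotonicity, its volume is bounded.

It remains to bound the volume of the quotient of $\{\tau\le\tau_1/4\}$ for the Hilbert metric of $\mc T=\{\tau<\tau_1\}$. Rescaling $U$, we may assume that $\tau_1=1$. In the affine chart $y_0=1$,
\[
\mc T=\left\{(x,\zeta):|\zeta|<|x|^{1-a}\right\}.
\]
Fix a unit vector $o$, and a ball $B\subset\R^{d-3,1}$ around $o$ on which $|x|>1/2$. With $r=2^{a-1}$, the domain $\mc T$ contains $B\times\{|\zeta|<r\}$.

The Hilbert unit ball of a product contains the convex hull of the unit balls of the factors. So the volume density of $\mc T$ at $(o,\zeta)$ is at most a constant times that of the disk, hence $O((r-|\zeta|)^{-3/2})$. The condition $\tau\le1/4$ reads $|\zeta|\le r^2$. The integral of the density over this disk is
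\[
O\left((r-r^2)^{-1/2}\right)=O\left((1-a)^{-1/2}\right)=O(p).
\]

The domain $\mc T$ is invariant under $(x,\zeta)\mapsto(e^tgx,e^{(1-a)t}\zeta)$, for $g\in{\rm SO}_0(d-3,1)$ and $t\in\R$. So the volume that we want is $O(p\,l\vol(C))$, where $l$ is the value of $|\log\chi_0|$ on a generator of $L/\langle\gamma\rangle$. The form $\log\chi_0$ has bounded norm and vanishes on the primitive vector $\gamma$, so $l=O(1/p)$.
\end{proof}

\subsection{The fillings are distinct}
We tell the fillings apart by the Gromov norm on $H_{d-1}$. Let $\hat Y$ be obtained by gluing two copies of $Y$ along their peaks of type 1, and taking the component that corresponds to $N$. It carries a piecewise hyperbolic metric which does not depend on $(p,q)$.

\begin{fact}[Rivin--Hodgson \cite{RH}]\label{fact:rh}
The polar dual of a compact convex polyhedron of $\H^3$, that is, the spherical complex of its outward unit normals, has no closed geodesic of length at most $2\pi$.
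\end{fact}

\begin{lemma}\label{lem:cat}
If $m$ is large, then $\hat Y$ is locally ${\rm CAT}(-1)$.
\end{lemma}

\begin{proof}
By the link condition \cite[Ch.\,II.5]{BH}, it suffices to show that the normal links of the strata are ${\rm CAT}(1)$. For corners, they are circles of length $2\pi$ or $8\pi/3$. For peaks, they are $T$ or $T\sqcup T$. The cone angles of $T$ are at least $2\pi$, so we only need to exclude closed geodesics shorter than $2\pi$. For large $m$, such a geodesic lifts to a closed geodesic of $\E$.

In the upper half-space, consider the convex polyhedron lying above all the hemispheres of radius $\sqrt3/2$ centered on $\Z^2$. It has a 4-valent vertex over the center of each square, and exterior dihedral angles $\arccos(1/3)$. This is the angle between $\omega_1$ and $\omega_3$, so the polar dual of the polyhedron is $\E$. Truncating the polyhedron far away, we see that each bounded part of $\E$ lies in the polar dual of a compact polyhedron. Now apply Fact \ref{fact:rh}.
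\end{proof}

Thus $\hat Y$ is aspherical, with Gromov hyperbolic fundamental group.

\begin{fact}[Mineyev \cite{Mi}]\label{fact:mineyev}
On the real homology of a Gromov hyperbolic group, the Gromov seminorm $\|\cdot\|_1$ is a norm in every degree at least $2$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:B}, Property (3)]
For a closed $d$-manifold $M$, let $\nu(M)$ be the infimum of the numbers $\nu$ such that $H_{d-1}(M;\R)$ is spanned by integral classes of Gromov seminorm at most $\nu$. This is a finite homotopy invariant. We show that $\nu(N(p,q))\to\infty$ as $p\to\infty$.

Let $f:N(p,q)\to\hat Y$ collapse the cores $C\times\mathbb S^1$ and the added hypersurfaces $C\times T$ onto the peaks $C$. Fix a peak $C$ of type 0. By excision and the K\"unneth formula, we have a homomorphism
\[
\partial:H_{d-1}(\hat Y)\to H_{d-1}\big(C\times({\rm cone}(T),T)\big)\to H_{d-3}(C)\otimes H_1(T)=L,
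\]
which does not depend on $(p,q)$. The composition $\partial f_*$ factors through the group $H_{d-3}(C)\otimes H_2(W,T)$, where $W$ is the solid torus. Therefore $\partial f_*(b)=\pm k\gamma$, where $k$ is the intersection number of $b$ with the core circle of $W$.

We claim that $k\ne0$ for some class $b$. To a loop in $Y^\circ$ associate a vector of $\Z^2$, by adding $(1,0)$, $(0,1)$, $(-1,0)$, $(0,-1)$ whenever it crosses a facet with index $0$, $2$, $4$, $6$ respectively. The contributions cancel around each corner, so this is a homomorphism. Folding the double, we get a homomorphism $\pi_1(N)\to\Z^2$. On every torus of type 0 it is the inclusion $L\subset\Z^2$. Compose it with a non-zero integral linear form that vanishes on $\gamma$. The result is a class in $H^1(N(p,q);\Z)$ which is non-zero on the core circle. Its Poincar\'e dual proves the claim.

Hence every spanning set of integral classes contains a class $b$ with $|\partial f_*(b)|\ge|\gamma|$. The space $H_{d-1}(\hat Y;\R)$ is finite-dimensional. So Fact \ref{fact:mineyev} gives $c>0$, independent of $(p,q)$, such that
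\[
\|b\|_1\ge\|f_*b\|_1\ge c\,|\partial f_*(b)|\ge c\,|\gamma|\ge c\,p.\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{thm:B}, and Theorem \ref{thm:A} follows.

\end{document}
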